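\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Ex}{Example}[section]
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title[Semisimple field theories and stable classes in Chow rings]{Semisimple field theories and stable classes in the Chow rings of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Givental--Teleman classification of semisimple field theories holds modulo rational equivalence, which answers a question of Pandharipande. Thus a semisimple Frobenius manifold determines not only the tau function of a homogeneous theory, but all of its algebraic cycle classes on the moduli spaces of stable curves. By the same method we prove a Chow version of the Mumford conjecture: the inverse limit of the Chow rings of the moduli spaces of smooth curves under stabilization is the polynomial ring in the kappa classes.
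\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A guiding principle in the study of 2D topological field theories and integrable systems is that a semisimple Frobenius manifold, which records only genus zero data, determines the theory in all genera. For partition functions this is the content of the Dubrovin--Zhang theory \cite{DZ}, in which the linearization of the Virasoro symmetries singles out one deformation of the principal hierarchy. Liu, Wang and Zhang introduced super tau-covers in \cite{LWZ1} as a way to show that this deformation is bihamiltonian, and they completed the proof in \cite{LWZ2}; see \cite{BLS,BR} for later developments. For cohomology classes on the moduli spaces $\Mb_{g,n}$, the principle is Teleman's theorem \cite{Tel}, which establishes Givental's formula \cite{Giv} for every semisimple cohomological field theory.

The theories that arise in algebraic geometry carry finer information. Gromov--Witten classes, Witten's $r$-spin classes and Chern characters of Verlinde bundles are algebraic cycles, and they satisfy the axioms of a field theory in the Chow rings $A^*(\Mb_{g,n})$. These rings are much larger than their images in cohomology; already $A_0(\Mb_{1,11})$ is infinite-dimensional. In his ICM address \cite{Pan}, Pandharipande asked whether the Givental--Teleman classification holds for semisimple Chow field theories with unit. Particular theories can be computed in the Chow ring by the Grothendieck--Riemann--Roch theorem \cite{Mum} or by torus localization \cite{Giv,Jan}. To our knowledge the general question has remained open. Teleman's proof rests on Harer stability \cite{Har} and on the Mumford conjecture, proved by Madsen and Weiss \cite{MW}. Both are theorems of topology, whereas the Chow ring of $\M_g$ has been determined only in low genus, see \cite{CL}.

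We answer the question affirmatively, with or without unit. We prove that two semisimple Chow field theories which are numerically equivalent are equal (Theorem \ref{rigid}). Combined with Teleman's theorem, this shows that every semisimple Chow field theory is given by Givental's formula
\[
\Omega_{g,n}=(RT\omega)_{g,n}\quad\text{in } A^*(\Mb_{g,n}),
\]
and in particular consists of tautological classes (Theorem \ref{class}). In the homogeneous case all its cycle classes are determined by the Frobenius manifold.

The method also applies to the Mumford conjecture itself. Let $\M_g^1$ be the moduli space of smooth curves with a nonzero tangent vector. Attaching a handle defines ring homomorphisms $A^*(\M^1_{g+1})\to A^*(\M^1_g)$. We prove, using the Madsen--Weiss theorem as an input, that
\[
\varprojlim_g A^*(\M_g^1)=\C[\kappa_1,\kappa_2,\dots],
\]
the limit being taken degree by degree (Theorem \ref{mumford}).

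Both results are reduced to a vanishing theorem for characteristic classes that depend only on the normalization of a nodal curve. To prove it, we present a branched cover of degree $m$ as a spectral curve and use induction on $m$. The new components which appear in the stable reduction of degenerate spectral curves are covers of a simpler type. The class therefore descends to a space of polynomials, whose Chow ring is elementary. Branched covers were used in a different, topological way in Bianchi's approach to the Mumford conjecture \cite{Bia}. The reduction to the vanishing theorem uses the nilpotence theorem of Voevodsky and Voisin \cite{Voe,Voi1}, and is modelled on the contractibility of the Ran space \cite{BD}.

Sec.\,\ref{sec2} fixes the conventions and contains two lemmas on cycle classes. The vanishing theorem is proved in Sec.\,\ref{sec3}. In Sec.\,\ref{sec4} we classify semisimple Chow field theories and give examples, and in Sec.\,\ref{sec5} we compute the stable Chow ring. Sec.\,\ref{sec6} discusses what remains open.

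\section{Families of curves and descent of cycle classes}\label{sec2}

We work over $\C$, and Chow groups and cohomology have complex coefficients. A \emph{variety} is smooth, connected and quasi-projective. For a variety $V$ we fix an algebraic closure $K_V$ of $\C(V)$, and generic fibres are always taken over $K_V$. An \emph{alteration} of $V$ is a variety $V'$ with a projective, generically finite surjection to $V$ and an embedding $\C(V')\subset K_V$. Pull-back to an alteration is injective on Chow rings, so we identify a class with its pull-back and check identities after alteration.

A \emph{family} over $V$ is a finite, possibly empty, disjoint union of families of pointed stable curves, each with at least one marking. Since the stacks $\Mb_{g,n}$ are proper, a pointed stable curve over $K_V$ extends to a family after an alteration, uniquely up to further alteration. After an alteration we may also assume that a family is glued from smaller families according to the dual graph of its generic fibre.

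For use in Sec.\,\ref{sec5}, we allow a ``class'' in this section and the next to be a sequence of classes indexed by large integers $G$. An equality then means equality for all sufficiently large $G$, with a bound that depends on the equality. This is harmless, because each identity below is deduced from finitely many earlier ones, chosen independently of $G$.

\begin{Def}
Let $\rho\colon W\to Z$ be a projective surjection from a finite disjoint union of varieties to a scheme of finite type. A class $\gamma\in A^k(W)$ is \emph{constant on fibres} if $u^*\gamma=v^*\gamma$ for every variety $S$ and all $u,v\colon S\to W$ with $\rho u=\rho v$.
\end{Def}

The first lemma is a special case of Kimura's descent theorem \cite{Kim}.

\begin{Lem}\label{descent}
If $\rho\colon W\to Z$ is an alteration and $\gamma$ is constant on fibres, then $\rho^*\rho_*\gamma=(\deg\rho)\gamma$.
\end{Lem}
\begin{proof}
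The operator $\rho^*\rho_*$ is given by the refined pull-back of the diagonal of $Z$, which is a cycle on $W\times_ZW$. Resolving its components, we get $\rho^*\rho_*=\sum n_iv_{i*}u_i^*$ with $\rho u_i=\rho v_i$. Hence $\rho^*\rho_*\gamma=\sum n_iv_{i*}v_i^*\gamma=\gamma\cdot\rho^*\rho_*1$.
\end{proof}

Next let $\cC\to V$ be a family with connected fibres, and let $p,q$ be arbitrary sections. For $I\subset\{1,\dots,N\}$, denote by $\sigma_I$ the section of the fibre power $\cC^N\to V$ that equals $q$ in the positions $I$ and $p$ in the others. The first half of the following proof is a spreading argument of the kind used for modified diagonals in \cite{Voi2}.

\begin{Lem}\label{nil}
The following holds for all large $N$. Let $\gamma\in A^k(W)$ be constant on the fibres of $\rho\colon W\to\cC^N$, and let $\tilde\sigma_I\colon V'\to W$ be lifts of the $\sigma_I$ over an alteration of $V$. Then
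\[
\sum_I(-1)^{|I|}\tilde\sigma_I^*\gamma=0.
\]
\end{Lem}
\begin{proof}
For a scheme $S$ of finite type over $V$, put
\[
\Delta_N=\sum_I(-1)^{|I|}\sigma_{I*}\colon A_*(S)\to A_*(S\times_V\cC^N).
\]
These maps commute with proper push-forward and with restriction to open sets, and $\Delta_{N+N'}=\Delta_{N'}\Delta_N$. We show by Noetherian induction that for each closed subset $Z\subset V$ there is an $N$ such that $\Delta_N=0$ for all $S$ over $Z$.

By \cite{Voe,Voi1}, a zero-cycle of degree zero on a smooth projective connected curve has a vanishing external power. Over a geometric generic point of $Z$, the cycle $p-q$ is a sum of push-forwards of such cycles from the normalized components of the fibre. So it has a vanishing external power as well. Thus $\Delta_N[U]=0$ for some $N$ and some nonempty smooth open set $U\subset Z$. For $S$ over $U$, the map $\Delta_N$ is the refined product over $U$ with $\Delta_N[U]$, so it vanishes. For $S$ over $Z$, the image of $\Delta_N$ is therefore supported over $Z\setminus U$, and by induction it is killed by some $\Delta_{N'}$. In particular $\Delta_N[V]=0$ for all large $N$.

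For a proper surjection $\rho$ the sequence
\[
A_*(W\times_{\cC^N}W)\xrightarrow{\ p_{1*}-p_{2*}\ }A_*(W)\xrightarrow{\ \rho_*\ }A_*(\cC^N)\to0
\]
is exact \cite{Kim}. Consider the map $A_*(W)\to A_*(V)$ that multiplies by $\gamma$ and pushes forward. It kills the image of $p_{1*}-p_{2*}$, because $\gamma$ is constant on fibres. Hence it kills $\sum(-1)^{|I|}\tilde\sigma_{I*}[V']$, and the sum in the statement pushes forward to zero on $V$. This sum is constant on the fibres of $V'\to V$, so it vanishes by Lemma \ref{descent}.
\end{proof}

\section{Spectral curves and the vanishing theorem}\label{sec3}

In this section we study classes that depend only on the normalization of a curve.

\begin{Def}\label{inv}
An \emph{invariant} of degree $k$ assigns a class $a(Y)\in A^k(V)$ to every family $Y$ over every variety $V$, so that
\begin{enumerate}
\item $a$ commutes with pull-back along arbitrary morphisms of varieties;
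\item $a(Y)$ depends only on the unordered list of the normalizations of the non-rational components of the generic fibre of $Y$.
\end{enumerate}
It is \emph{numerically trivial} if $\deg a(Y)=0$ whenever $V$ is projective of dimension $k$.
\end{Def}

The Chern classes of the Hodge bundle are examples of invariants. We shall show that numerically trivial invariants vanish. For $k=0$ this is seen by restriction to a point. We therefore fix a numerically trivial invariant $a$ of degree $k\ge1$, and \emph{assume in this section that those of smaller degree vanish}.

\begin{Lem}\label{tate}
Let $X$ be a projective bundle over a projective space, $\rho\colon X'\to X$ an alteration, $\cD$ a family over $X'$ and $Y$ a family over $V$. If the class $a(\cD\sqcup Y)\in A^k(X'\times V)$ is constant on the fibres of $\rho\times\mathrm{id}$, then it is the pull-back of $a(Y)$.
\end{Lem}
\begin{proof}
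For $z\in A_j(X')$ with $j>0$, the rule $Y\mapsto \mathrm{pr}_{V*}\bigl(z\cdot a(\cD\sqcup Y)\bigr)$ is a numerically trivial invariant of degree $k-j$, so it is zero. By Lemma \ref{descent}, the class $a(\cD\sqcup Y)$ comes from $A^*(X\times V)=A^*(X)\otimes A^*(V)$. We have just seen that its components of positive degree in $X$ vanish. So it is the pull-back of $a(\cD_\xi\sqcup Y)$, where $\xi\in X'(\C)$ is any point.

It remains to show that a constant curve can be deleted. Its normalized components may be treated one at a time. Take a nodal plane model of such a component and add general lines to make its degree $d$ at least $4$. Fix a smooth point on it. The nodal plane curves of degree $d$ that pass through this point and are smooth there form a family over an open subset $U$ of some $\PP^n$, and this family contains a union of lines. Since $A^*(\PP^n\times V)\to A^*(U\times V)$ is onto, the restriction of a class to $\{u\}\times V$ does not depend on $u\in U$. The claim now follows from property (2).
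\end{proof}

In the rest of this section a \emph{curve} over an algebraically closed field is smooth, projective and connected, and a nodal curve stands for the formal sum of its normalized components. For any finite sum $Y$ of curves over $K_V$, the class $a(Y)$ is defined on an alteration of $V$. We write
\[
D\sim D'\quad\text{if}\quad a(D+Y)=a(D'+Y)\ \text{ for all sums $Y$ of curves over }K_V.
\]
This equivalence relation is compatible with addition, and $\PP^1\sim0$. Consider the statement
\begin{itemize}
\item[$(P_{m,g})$] for every $V$ and every morphism $D\to C$ of degree $m$ between curves over $K_V$, with $C$ of genus $g$, we have $D\sim mC$.
\end{itemize}
It is trivial for $m=1$. We prove it by induction on $(m,g)$ in the lexicographic order.

We first recall how covers degenerate; see \cite{BPR,EP}. Let $K\supset\C$ be algebraically closed, and let $L$ be the field of Puiseux series in $t$ over $K$, with valuation $v$. A \emph{vertex} of a curve $C$ over $L$ is a valuation $w$ of $L(C)$ that extends $v$ and whose residue field is transcendental over $K$. Its value group is $\mathbb Q$, and its residue field is the function field of a curve $C_w$ over $K$. We use three standard facts.
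\begin{enumerate}
\item[(a)] The components of the special fibre of a nodal model of $C$ define vertices, and $C_w$ is rational for all other vertices.
\item[(b)] The vertices of $L(x)$ are the Gauss valuations in the coordinates $s=(x-b)/t^r$, where $b\in L$ and $r\in\mathbb Q$.
\item[(c)] The vertices of a finite cover of $C$ are the extensions of the vertices of $C$.
\end{enumerate}

Let $F$ be a monic polynomial in $y$ over the function field of a curve, with prime factorization $\prod F_i^{n_i}$. We put $[F]=\sum n_i[F_i]$, where $[F_i]$ is the curve obtained by adjoining a root of $F_i$. If $F\in L(C)[y]$ is separable, we denote by $[F]_w$ the sum of the residue curves of the vertices of $[F]$ above $w$.

\begin{Lem}\label{hensel}
Suppose that $F\in L(C)[y]$ is monic, separable and $w$-integral, with reduction $\bar F=\prod F_i^{n_i}$. Then the summands of $[F]_w$ can be divided into groups so that the $i$-th group consists of covers of $[F_i]$ whose degrees add up to $n_i$.
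\end{Lem}
\begin{proof}
The vertices above $w$ correspond to the monic irreducible factors of $F$ over the henselization of $L(C)$ at $w$. By Hensel's lemma such a factor reduces to a power $F_i^e$, and the corresponding residue field contains a root of $F_i$. The value group is divisible and the residue characteristic is zero, so there is neither ramification nor defect. Hence the residue field has degree $e\deg F_i$ over $K(C_w)$, that is, degree $e$ over the function field of $[F_i]$.
\end{proof}

All our polynomials have the form
\begin{equation}\label{spec}
F=y^m+f_2y^{m-2}+\dots+f_m,\qquad m\ge2.
\end{equation}
The only $m$-th power of this form is $y^m$. So if $K=K_V$ and $(P_{m',g})$ holds for all $m'<m$ and all $g$, then Lemma \ref{hensel} gives
\begin{equation}\label{red}
[F]_w\sim[\bar F]\qquad\text{whenever }\bar F\ne y^m.
\end{equation}

We apply this as follows. Suppose that a variety $X$ parametrizes polynomials $F_\xi$ on nodal base curves, and that the generic member is separable and has a smooth base curve. Choose an alteration $X'\to X$ with a family $\cD$ whose generic fibre is the corresponding sum $[F]$. Over a dense open set $U'\subset X'$ the same description holds for all fibres. Let $\xi'\in X'(K)$, with image $\xi\in X(K)$. Since $X'$ is smooth, there is a $K[[t]]$-point of $X'$ through $\xi'$ whose generic point lies in $U'$. It gives a separable polynomial $F_t$ on a curve $C$ over $L$, which specializes to $F_\xi$. By (a) and (c),
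\begin{equation}\label{arc}
\cD_{\xi'}=\sum_w[F_t]_w\quad\text{up to rational curves},
\end{equation}
where $w$ runs over the vertices of $C$.

\begin{Lem}\label{g0}
If $(P_{m',g})$ holds for all $m'<m$ and all $g$, then $(P_{m,0})$ holds.
\end{Lem}
\begin{proof}
A cover of $\PP^1$ of degree $m$ is $[F]$ for some polynomial
\[
F=y^m+\sum_{i=2}^m\sum_{j\ge0}c_{ij}x^jy^{m-i}\in K_V[x,y],\qquad F\neq y^m.
\]
Let $\nu$ be the maximum of $j/i$ over the pairs with $c_{ij}\ne0$. Divide these pairs into the set $I$ where $j=i\nu$ and the set $J$ where $j<i\nu$. Denote by $F^{\rm top}$ the sum of $y^m$ and the terms indexed by $I$. We prove $[F]\sim0$ for all such $F$ and all $V$ by lexicographic induction on $(\nu,|I|)$. This is legitimate because $m!\,\nu$ is a nonnegative integer.

If $F$ is reducible, its components have degree less than $m$ over $\PP^1$, and we are done. So let $F$ be irreducible; then $\nu>0$. Choose $(i_0,j_0)\in I$, and translate $x$ so that
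\begin{equation}\label{slice}
c_{i_0,j_0-1}=0.
\end{equation}
This changes neither $\nu$ nor $F^{\rm top}$. If now $J=\emptyset$, then $F$ is quasi-homogeneous and $[F]$ is rational. Assume that $J\ne\emptyset$.

For $(i,j)\in J$ put $d_{ij}=m!(i\nu-j)$, and let $e>0$ be a common multiple of these positive integers. Let $(\lambda,\mu)\in(\C^*)^2$ act on $(\C^I\setminus0)\times(\C^J\setminus0)$ by multiplying the coordinates $z_{ij}$ by $\lambda$ on $I$, and by $\lambda^{ie/d_{ij}}\mu$ on $J$. The quotient $X$ is a projective bundle over a projective space. Put $c_{ij}=z_{ij}^{ie}$ on $I$ and $c_{ij}=z_{ij}^{d_{ij}}$ on $J$. The action multiplies $c_{ij}$ by $(\lambda^e\mu^{m!\nu})^i(\mu^{m!})^{-j}$, which amounts to rescaling $x$ and $y$. So each point $\xi$ of $X$ defines a polynomial $F_\xi$ up to rescaling. It satisfies \eqref{slice}, and it has a nonzero coefficient in $I$ and a nonzero coefficient in $J$. The given $F$ comes from a point of $X(K_V)$; in particular the generic member is separable. Choose $X'$ and $\cD$ as above.

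We claim that for every variety $S$ and every $\xi'\in X'(K_S)$,
\begin{equation}\label{claim}
\cD_{\xi'}\sim[F_\xi].
\end{equation}
We use \eqref{arc}, and describe each vertex $w$ by $x=b+t^rs$ as in (b).

\emph{Case 1: $r=0$ and $v(b)\ge0$.} This is a single vertex, at which $F_t$ reduces to $F_\xi\ne y^m$. By \eqref{red} it contributes $[F_\xi]$.

\emph{Case 2: $w(x)<0$.} Substitute $x=t^{w(x)}x'$ and $y=t^{\nu w(x)}y'$, and make the polynomial monic. It becomes $w$-integral with reduction $F_\xi^{\rm top}(\bar x',y')\ne y'^m$. Here $\bar x'$ is either a nonzero constant or a coordinate on the residue curve. In both cases all components are rational, so $[F_t]_w\sim0$ by \eqref{red}.

\emph{Case 3: $r>0$ and $v(b)\ge0$.} Let $c'_{ij}$ be the coefficients of $F_t(x+b,y)$. They are integral, they vanish for $j>i\nu$, and for $j=i\nu$ they are the coefficients of $F_t$. One of the latter is a unit, so
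\[
r':=\min_{i,j}\frac{v(c'_{ij})+rj}{i}\le r\nu.
\]
The polynomial $t^{-mr'}F_t(b+t^rs,t^{r'}y)$ is $w$-integral, and its reduction $Q(s,y)$ differs from $y^m$. By \eqref{red}, $[F_t]_w\sim[Q]$.

If $r'<r\nu$, then the terms with $j=i\nu$ disappear in $Q$, so $Q$ has a smaller value of $\nu$. If $r'=r\nu$, then $Q^{\rm top}=F_\xi^{\rm top}$, and $v(c'_{ij})>0$ whenever $j<i\nu$. The latter means that
\[
F_\xi(x,y)=F_\xi^{\rm top}(x-\bar b,y).
\]
As $F_\xi$ has a nonzero coefficient in $J$, we have $\bar b\ne0$. Then \eqref{slice} forces the coefficient $c_{i_0j_0}$ of $F_\xi$ to vanish. So $Q$ has the same $\nu$ as $F$ and a smaller set $I$. In both situations $[Q]\sim0$ by induction. This proves \eqref{claim}.

Let $Y$ be a family over $V$. By \eqref{claim}, the class $a(\cD\sqcup Y)$ is constant on the fibres of $X'\times V\to X\times V$. By Lemma \ref{tate} it is the pull-back of $a(Y)$. After an alteration of $V$, the point of $X(K_V)$ given by $F$ lifts to a morphism $V\to X'$. Restricting to its graph and using \eqref{claim} once more, we obtain $a([F]+Y)=a(Y)$.
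\end{proof}

\begin{Lem}\label{gpos}
Let $m\ge2$ and $g\ge1$. If $(P_{m',g'})$ holds for all $(m',g')<(m,g)$, then $(P_{m,g})$ holds.
\end{Lem}
\begin{proof}
Let $D\to C$ be given, together with a sum of curves $Y$. After an alteration, $Y$ extends to a family over $V$, and $C$ extends to a family $\pi\colon\cC\to V$ with one marking $p$. Let $\cL$ be a high power of $\omega_\pi(p)$. Take a primitive element of $K_V(D)$ over $K_V(C)$ with trace zero, and multiply it by a section of $\cL|_C$ that clears its poles. Its characteristic polynomial $F$ has the form \eqref{spec} with $f_i\in H^0(C,\cL^i)$, and $[F]=D$.

Thus $F$ is a nonzero $K_V$-point of the vector bundle $E=\bigoplus_{i=2}^m\pi_*\cL^i$. The weighted projective stack of $E$, with weights $2,\dots,m$, is proper over $V$. So after an alteration, and after twisting $\cL$ by a line bundle from $V$, we may assume that $F$ is a nowhere vanishing section of $E$. Let $X$ be the complement of the zero section in $E$, and choose $X'$ and $\cD$ as before.

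A point $\xi\in X(K_S)$ gives a fibre $\cC_\xi$ and a polynomial $F_\xi$ on it. Let $[F_\xi]$ be the sum of the $[F_\xi|_{C_1}]$ over the normalized components $C_1$ of $\cC_\xi$. We claim that \eqref{claim} holds again. There are three kinds of vertices in \eqref{arc}.
\begin{itemize}
\item The vertex is a component $C_1$ with $F_\xi|_{C_1}\ne y^m$. It contributes $[F_\xi|_{C_1}]$ by \eqref{red}.
\item The vertex is a component $C_1$ with $F_\xi|_{C_1}=y^m$. Then $\cC_\xi$ is reducible, since $\xi$ is not on the zero section. All components of a reducible one-pointed stable curve of genus $g$ have genus less than $g$. By Lemma \ref{hensel} and the hypothesis, the contribution is $mC_1=[F_\xi|_{C_1}]$.
\item The vertex is not a component. Then its residue curve is rational, and the curves above it are covers of $\PP^1$ of degree at most $m$. They are equivalent to $0$ by the hypothesis.
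\end{itemize}

By Lemma \ref{descent}, $a(\cD\sqcup Y)$ is the pull-back of a class $\beta\in A^k(X)$. For any $u\colon S\to X$ we have $u^*\beta=a([F_\xi]+Y)$, where $\xi$ is the image of the generic point, because $u$ lifts to $X'$ after an alteration. Since $X$ is open in a vector bundle, $\beta$ is the pull-back of some $\beta_0\in A^k(V)$. Taking for $u$ the section $F$, we get $\beta_0=a(D+Y)$.

Now let $S$ be the complement of the zero section in the vector bundle
\[
\{(s_1,\dots,s_m)\in(\pi_*\cL)^{\oplus m}: s_1+\dots+s_m=0\},
\]
and let $u(s)=\prod(y-s_i)$. Here $[F_\xi]=mC$, so $\beta_0$ and $a(mC+Y)$ have the same pull-back to $S$. We may have chosen $\cL$ so that this bundle has rank greater than $k$. Then $A^k(V)\to A^k(S)$ is injective, and $\beta_0=a(mC+Y)$.
\end{proof}

\begin{Th}[Vanishing theorem]\label{vanish}
Every numerically trivial invariant is zero.
\end{Th}
\begin{proof}
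We use induction on $k$ as set up above. By Lemmas \ref{g0} and \ref{gpos}, all the statements $(P_{m,g})$ hold. Every curve covers $\PP^1$, so every curve is equivalent to $0$, and $a(Y)=a(\emptyset)$. The class $a(\emptyset)$ is pulled back from a point, so it vanishes for $k\ge1$.
\end{proof}

\section{The classification of semisimple Chow field theories}\label{sec4}

We begin by recalling the definitions, following \cite{Pan,PPZ}. Let $H$ be a finite-dimensional vector space with a nondegenerate symmetric bilinear form $\eta$.

\begin{Def}
A \emph{Chow field theory} on $(H,\eta)$ is a system of $S_n$-equivariant linear maps
\[
\Omega_{g,n}\colon H^{\otimes n}\to A^*(\Mb_{g,n}),\qquad n\ge1,\quad 2g-2+n>0,
\]
such that the pull-backs of $\Omega_{g,n}$ to $\Mb_{g-1,n+2}$ and to $\Mb_{g_1,n_1+1}\times\Mb_{g_2,n_2+1}$ under the gluing maps are $\Omega_{g-1,n+2}$ and $\Omega_{g_1,n_1+1}\otimes\Omega_{g_2,n_2+1}$, with $\eta^{-1}$ inserted at the node. It \emph{has a unit} $\mathbf 1\in H$ if inserting $\mathbf 1$ amounts to pulling back by the forgetful map, and $\Omega_{0,3}(u,v,\mathbf 1)=\eta(u,v)$.
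\end{Def}

The formula $\eta(uv,w)=\Omega_{0,3}(u,v,w)$ makes $H$ a commutative algebra. The theory is \emph{semisimple} if $H$ has a basis of orthogonal idempotents $e_i$. Put $\theta_i=\eta(e_i,e_i)$. The degree zero part $\omega$ of $\Omega$ is then given by $\omega_{g,n}(e_i,\dots,e_i)=\theta_i^{1-g}$, and it vanishes on all other tuples of basis vectors.

Let $\Omega\neq\Omega'$ be semisimple Chow field theories on $(H,\eta)$ whose classes are numerically equivalent. They have the same degree zero part $\omega$. Let $k\ge1$ be the least degree in which they differ for some $(g,n)$, and let $\alpha$ be the degree $k$ part of $\Omega-\Omega'$. Numerical and rational equivalence agree on $\Mb_{0,n}$ \cite{Keel}, so $\alpha_{0,n}=0$. By the gluing axioms, the pull-back of $\alpha$ under the gluing map of a stable graph is
\begin{equation}\label{lin}
\sum_{v}\alpha_v\otimes\bigotimes_{v'\ne v}\omega_{v'},
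\end{equation}
where $v,v'$ run over the vertices of the graph and $\eta^{-1}$ is inserted on the edges.

\begin{Lem}\label{balance}
Let $\pi\colon\Mb_{g,n+1}\to\Mb_{g,n}$ be the forgetful map. For any idempotent $e\in H$,
\[
\alpha_{g,n+1}(v_1,\dots,v_n,e)=\pi^*\alpha_{g,n}(ev_1,v_2,\dots,v_n).
\]
\end{Lem}
\begin{proof}
Consider the class $\gamma=\alpha_{g,n+N}(v_1,\dots,v_n,e,\dots,e)$, and the map from $\Mb_{g,n+N}$ to the $N$-th fibre power of the universal curve over $\Mb_{g,n}$. We claim that $\gamma$ is constant on its fibres.

Given a variety $S\to\Mb_{g,n+N}$, compute the pull-back of $\gamma$ by applying \eqref{lin} to the dual graph of the generic fibre. The components that are contracted when the last $N$ markings are forgotten form rational trees, and they carry only $\omega$. Since $e^2=e$, such a tree inserts $e$ at a new point, or multiplies the insertion at an old marking by $e$, or multiplies the bivector at an old node by $e$. The resulting insertions, and the remaining components with their special points, depend only on the map from $S$ to the fibre power. This proves the claim.

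Take a variety $V$ with a projective, generically finite surjection to $\Mb_{g,n+1}$. Let $\cC$ be the pull-back of the universal curve over $\Mb_{g,n}$, let $p$ be its first marking, and let $q$ be the section given by the last point. Apply Lemma \ref{nil}, with $W$ a resolution of the components of $V\times_{\Mb_{g,n}}\Mb_{g,n+N}$. By the computation above,
\[
\tilde\sigma_I^*\gamma=\begin{cases}
\pi^*\alpha_{g,n}(ev_1,v_2,\dots,v_n),&I=\emptyset,\\
\alpha_{g,n+1}(v_1,\dots,v_n,e),&|I|=N,\\
\alpha_{g,n+1}(ev_1,v_2,\dots,v_n,e),&\text{otherwise.}
\end{cases}
\]
For odd $N$ the terms of the third kind cancel in the alternating sum, and the other two have opposite signs.
\end{proof}

\begin{Th}[Rigidity of semisimple theories]\label{rigid}
Two semisimple Chow field theories on $(H,\eta)$ that are numerically equivalent are equal.
\end{Th}
\begin{proof}
Suppose not, and define $\alpha\ne0$ as above. By Lemma \ref{balance} and symmetry, $\alpha_{g,n}(e_{i_1},\dots,e_{i_n})=0$ unless all the indices agree. Fix $i$ and put
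\[
a_{g,n}=\theta_i^{g-1}\alpha_{g,n}(e_i,\dots,e_i).
\]
These classes are symmetric, vanish in genus zero, and satisfy $\pi^*a_{g,n}=a_{g,n+1}$ by Lemma \ref{balance}. By \eqref{lin}, the pull-back of $a_{g,n}$ under any gluing map is the sum of the classes $a$ of the vertices.

For a family $Y$, let $a(Y)$ be the sum of the pull-backs of the $a_{g,n}$ over its connected components. Then $a(Y)$ is a sum of contributions of the pointed normalized components of the generic fibre. Rational components contribute zero. The other contributions do not depend on the markings, since any two sets of markings can be compared with their union. So $a$ is an invariant, and it is numerically trivial. Theorem \ref{vanish} gives $a=0$ for each $i$, which contradicts $\alpha\ne0$.
\end{proof}

To state the classification we recall Givental's formula. Let $T\in z^2H[[z]]$, and let $R\in\mathrm{Id}+z\,\mathrm{End}(H)[[z]]$ satisfy $R(z)R^*(-z)=\mathrm{Id}$. Put
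\[
(T\omega)_{g,n}(v_1,\dots,v_n)=\sum_{l\ge0}\frac1{l!}\,\pi_{l*}\,\omega_{g,n+l}\bigl(v_1,\dots,v_n,T(\psi_{n+1}),\dots,T(\psi_{n+l})\bigr),
\]
where $\pi_l$ forgets the last $l$ markings. The class $(RT\omega)_{g,n}$ is a sum over stable graphs $\Gamma$, with weights $1/|\mathrm{Aut}\,\Gamma|$, of push-forwards under the gluing maps. One places $T\omega$ at each vertex, $R^{-1}(\psi_i)v_i$ at the $i$-th leg, and
\[
\frac{\eta^{-1}-R^{-1}(\psi')\,\eta^{-1}R^{-1}(\psi'')^{t}}{\psi'+\psi''}
\]
at each edge. The verification of the axioms for $RT\omega$ in \cite[Sec.\,2]{PPZ} uses only the rules for intersecting and pushing forward strata and $\psi$-classes, which hold in the Chow ring. So $RT\omega$ is a Chow field theory.

\begin{Th}[Givental--Teleman classification in the Chow ring]\label{class}
For every semisimple Chow field theory $\Omega$ there are $R$ and $T$ as above such that
\[
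\Omega_{g,n}=(RT\omega)_{g,n}\quad\text{in }A^*(\Mb_{g,n})
\]
for all $g$ and $n$. If $\Omega$ has a unit, one can take $T=z(\mathrm{Id}-R^{-1}(z))\mathbf 1$. If moreover $\Omega$ is homogeneous with respect to an Euler vector field, then $R$, and hence $\Omega$, is determined by its Frobenius manifold.
\end{Th}
\begin{proof}
Teleman's theorem \cite{Tel} gives all these statements for the image of $\Omega$ in cohomology. The Chow field theories $\Omega$ and $RT\omega$ are then numerically equivalent, and Theorem \ref{rigid} applies.
\end{proof}

\begin{Rem}
The theorems also hold with formal parameters. Replace Chow groups by series $\sum a_\gamma Q^\gamma$ with well-ordered support in a countable ordered $\mathbb Q$-vector space. The scalars then form an algebraically closed field that is abstractly isomorphic to $\C$, so Teleman's theorem applies. In our proof, Lemma \ref{nil} and Theorem \ref{vanish} are applied to each coefficient. This setting contains power series in Novikov variables and flat coordinates.
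\end{Rem}

\begin{Ex}
Let $X$ be a projective variety whose diagonal is rationally equivalent to a linear combination of products of cycles. This is so if $X$ is cellular, or if its derived category has a full exceptional collection. Then $A^*(X)=H^*(X)$, and by \cite{Beh} the Gromov--Witten classes of $X$, shifted to a formal point of $H^*(X)$, form a Chow field theory. If the big quantum cohomology of $X$ is generically semisimple, it follows that all these classes are tautological in $A^*(\Mb_{g,n})$ and are determined by the genus zero invariants. No torus action is needed.
\end{Ex}

\begin{Ex}
Witten's $r$-spin classes form a Chow field theory \cite{Pol}, whose generic shifts are semisimple. So their expression by tautological classes in \cite{PPZ} holds in the Chow ring.
\end{Ex}

\begin{Ex}
The factorization rules for Verlinde bundles are isomorphisms of vector bundles, so their Chern characters form a Chow field theory. Its algebra is the fusion algebra, which is semisimple. Hence the formula of \cite{MOPPZ} for these Chern characters holds in the Chow ring. In particular, a Verlinde bundle $\mathbb V$ of rank $r>0$ satisfies $\mathrm{ch}(\mathbb V)=r\exp(c_1(\mathbb V)/r)$ in $A^*(\M_{g,n})$.
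\end{Ex}

\begin{Ex}
Semisimplicity cannot be dropped from Theorem \ref{rigid}, as a variant of a construction of \cite{PZ} shows. Since $\Mb_{1,11}$ has a nonzero holomorphic $11$-form, there is a nonzero $z\in A_0(\Mb_{1,11})$ of degree zero. Let $H$ have a basis $b_1,\dots,b_{11},b_1',\dots,b_{11}'$ whose only nonzero pairings are $\eta(b_i,b_i')=1$. Put $\Omega_{1,11}(b_1,\dots,b_{11})=z$, extend this equivariantly, and let all other values on basis vectors be zero. The result is a nonzero Chow field theory that vanishes in cohomology.
\end{Ex}

\section{The stable Chow ring of the moduli spaces of curves}\label{sec5}

In this section we apply the vanishing theorem to arbitrary classes in large genus. Let $s\colon\Mb_{g,1}\to\Mb_{g+1,1}$ attach a fixed two-pointed curve of genus one. Since $A_0(\Mb_{1,2})=\C$, the map $s^*$ does not depend on this curve. The ring $A^*(\M_g^1)$ is the quotient of $A^*(\Mb_{g,1})$ by $\psi_1$ and the classes supported on the boundary. If the attached curve is smooth, then $s(\M_{g,1})$ meets a single boundary divisor, whose normal bundle pulls back to the tangent line at the marking. Also $s^*\psi_1=0$. So $s^*$ induces the \emph{stabilization map}
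\[
A^*(\M_{g+1}^1)\to A^*(\M_g^1),
\]
which preserves the classes $\kappa_i$.

A class in large genus can be evaluated on any family by attaching a large constant curve at the markings. We first formalize the resulting structure. Fix a finite set of \emph{labels}, some of which are declared \emph{rigid}; labels are needed only for the induction. A family is \emph{footed} if the labels are assigned to distinct markings, and each connected component has an unlabelled marking. Unlabelled markings are called \emph{feet}.

\begin{Def}
A \emph{footed class} of degree $k$ assigns $\alpha(Y)\in A^k(V)$ to each footed family $Y$ over $V$, compatibly with pull-back and with isomorphisms that preserve the labels, subject to the following rule.
\begin{itemize}
\item[(A)] Let $Y$ be obtained by gluing some markings, possibly none, of a constant smooth pointed rational curve $B$ to markings of a family $Y_0$. Suppose that $B$ has at least one further marking, and that all its further markings are feet. Then $\alpha(Y)=\alpha(Y_0)$, where the gluing points count as feet of $Y_0$.
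\end{itemize}
\end{Def}

A \emph{configuration} is a family $\cC$ with finitely many extra sections, which may meet each other, the markings and the nodes. The labels are distributed among the markings and the extra sections, with rigid labels only on markings, and the unlabelled ones are feet. A \emph{model} of the configuration is a family with one more marking for each extra section, which gives back $\cC$ and these sections when the additional markings are forgotten. Its fibres are obtained from those of $\cC$ by inserting rational trees. Models exist after an alteration.

For $r\ge0$, a configuration is \emph{$r$-attached} if on every irreducible component of every fibre the feet occupy more than $r$ distinct smooth points of the fibre. We then also call its models $r$-attached. A footed class of degree $k$ is \emph{numerically trivial} if, for some $r$, it has degree zero on all $r$-attached families over projective varieties of dimension $k$.

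\begin{Lem}\label{feet}
After an alteration, any configuration can be made $r$-attached by adding feet.
\end{Lem}
\begin{proof}
Let $d=\dim V$, embed $\cC$ in a projective space, and take many general hypersurfaces of degree greater than $d$. Containing a given curve imposes more than $d$ conditions on such a hypersurface, so none of them contains a component of a fibre. They therefore cut out divisors that are finite and flat over $V$, and these become unions of sections after an alteration. Each divisor meets every component of every fibre, no $d+2$ of them have a common point, and the number of nodes in a fibre is bounded.
\end{proof}

\begin{Prop}\label{footed}
A numerically trivial footed class $\alpha$ of degree $k$ vanishes on every $k$-attached family.
\end{Prop}
\begin{proof}
We use induction on $k$, for all sets of labels at once.

\emph{Step 1: all models of a $k$-attached configuration have the same class.}
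Let $x_1,\dots,x_l$ be the points of the generic fibre at which a tree has to be inserted. These are the nodes that carry a section, and the smooth points that carry at least two sections, markings included. After an alteration, inserting all possible trees gives a family $\mathcal Y$ over $V\times\prod_j\Mb_{0,n_j}$, and any model is its restriction to the graph of a map $V\to\prod_j\Mb_{0,n_j}$. The spaces $\Mb_{0,n}$ satisfy the K\"unneth formula and Poincar\'e duality for Chow groups \cite{Keel}. It thus suffices to show that $\alpha(\mathcal Y)$ integrates to zero over every product $\prod z_j$ of cycles of total dimension $d$, where $0<d\le k$.

Let $J$ be the set of $j$ with $\dim z_j>0$, so that $|J|\le d$. For $j\notin J$ we take $z_j$ to be a point. Form a new set of labels by deleting the labels that lie at the $x_j$ with $j\in J$, and adding one label for each branch at these points. A new label is rigid if $x_j$ is a node or carries a rigid label. For a family $Y'$ that is footed for the new labels, glue the trees with $j\in J$ to $Y'$ at the new labels, and put
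\[
\alpha'(Y')=\int_{\prod_{j\in J}z_j}\alpha(Y'\cup\text{trees}).
\]
This is a footed class of degree $k-d$.

It is numerically trivial, because $Y'\cup\text{trees}$ is $r$-attached whenever $Y'$ is $(r+2k)$-attached. To see this, start from the configuration of $Y'$. Glue the pairs of labels that came from nodes, which is possible since they are markings. Then put the deleted sections back in place of the new labels. If an unglued new label is a marking, let one of these sections be that marking, choosing the rigid one if there is one. At most $2k$ smooth points of a fibre are lost.

The integral we need is $\alpha'(Y_1)$, where $Y_1$ is a model of the following configuration. Normalize $\cC$ along those $x_j$, $j\in J$, that are nodes, and replace the sections at all $x_j$, $j\in J$, by the new labels. In each fibre this removes feet from at most $|J|$ points. So $Y_1$ is $(k-d)$-attached, and $\alpha'(Y_1)=0$ by induction.

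\emph{Step 2: adding a foot to a $k$-attached configuration does not change its class.}
By Step 1 we may write $\alpha(\cC)$ for this class. Repeating a foot does not change it, as one sees by putting the two copies on a three-pointed rational tail and applying (A). Now let $q$ be any section, and let $p$ be a foot on the same connected component. Add $N$ variable feet on this component. The scheme of models is projective and surjective over its $N$-th fibre power. On a resolution of this scheme, $\alpha$ gives a class that is constant on fibres by Step 1. In Lemma \ref{nil} the term $I=\emptyset$ is $\alpha(\cC)$, and all other terms are $\alpha(\cC+q)$. Hence $\alpha(\cC)=\alpha(\cC+q)$.

\emph{Step 3: reduction to an invariant.}
Regard an arbitrary footed family $Y$ as a configuration, and make it $k$-attached by Lemma \ref{feet}. Choose a model $Y^+$ and put $\bar\alpha(Y)=\alpha(Y^+)$. By Steps 1 and 2 this does not depend on the choices. So it is a class on $V$ by Lemma \ref{descent}, and it commutes with pull-back. It has three further properties.
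\begin{itemize}
\item If $Y$ is $k$-attached, then $\bar\alpha(Y)=\alpha(Y)$. Indeed, $Y^+$ is a model of the same configuration as $Y$ with more feet.
\item Forgetting a foot does not change $\bar\alpha$, provided that the resulting family is footed. Indeed, a choice of $Y^+$ before forgetting is also a valid choice afterwards.
\item $\bar\alpha$ satisfies (A). Indeed, we can add feet on $Y_0$ and constant feet on $B$, and apply (A) to $\alpha$.
\end{itemize}

Add a foot at a node of the generic fibre, and remove the resulting three-pointed bridge by (A). This shows that $\bar\alpha$ does not change when the node is cut and its branches are made feet. Next add a foot at a label and cut the new node. This moves the label to a separate constant three-pointed rational curve. Finally, a smooth rational connected component without labels can be deleted, by forgetting all but three of its feet and applying (A).

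Let $Y_*$ be the disjoint union of constant three-pointed rational curves, one for each label and carrying that label. For a family $Y$ put $a(Y)=\bar\alpha(Y\sqcup Y_*)$, with all markings of $Y$ regarded as feet. By the above, $a$ is an invariant, and $\bar\alpha(Y)=a(Y)$ for every footed $Y$. Since $Y^+$ can be chosen $r$-attached for any $r$, the invariant $a$ is numerically trivial. It vanishes by Theorem \ref{vanish}.
\end{proof}

We now bring in the topological input. Call a stable graph of $\Mb_{G,1}$ \emph{good} if the vertices other than the one that carries the marking have genus zero and span a forest. Fix $k\ge1$. Let $U_G\subset\Mb_{G,1}$ be the complement of the closures of all strata whose graphs have at most $k$ edges and are not good.

\begin{Lem}\label{top}
For large $G$, the image of $H^{2k}(\Mb_{G,1})\to H^{2k}(U_G)$ is spanned by tautological classes.
\end{Lem}
\begin{proof}
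The image lies in the lowest weight part of $H^{2k}(U_G)$. The localization sequences in Borel--Moore homology are right exact on lowest weight parts. So it suffices to show that, for each stratum of $U_G$ of codimension $c\le k$, the lowest weight part of its cohomology in degree $2k-2c$ is spanned by monomials in $\kappa$- and $\psi$-classes.

Such a stratum is a finite quotient of $\M_{G',n}\times\prod\M_{0,n_i}$ with $G'\ge G-k$ and $n\le2k+1$. The group $H^j(\M_{0,n_i})$ has weight $2j$, so only $j=0$ contributes. For large $G'$, the cohomology of $\M_{G',n}$ in degrees at most $2k$ is that of the polynomial ring in the $\kappa$- and $\psi$-classes \cite{Har,Loo,MW}.
\end{proof}

\begin{Th}[The stable Chow ring]\label{mumford}
For all $g\ge 1$ and $k\ge0$ there is a $G_0$ such that, for $G\ge G_0$, the image of the stabilization map $A^k(\M_G^1)\to A^k(\M_g^1)$ is spanned by monomials in the classes $\kappa_i$. Moreover,
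\[
\bigoplus_{k\ge0}\ \varprojlim_gA^k(\M_g^1)=\C[\kappa_1,\kappa_2,\dots].
\]
\end{Th}
\begin{proof}
Let $k\ge1$, and take any sequence $\beta_G\in A^k(\M_G^1)$. Extend $\beta_G$ to $\Mb_{G,1}$. By Lemma \ref{top}, for large $G$ we can subtract a tautological class to get $\alpha_G\in A^k(\Mb_{G,1})$ whose cohomology class vanishes on $U_G$. On $\M_G^1$ we have $\alpha_G=\beta_G-P_G(\kappa)$ for some polynomial $P_G$.

We take the set of labels to be empty. Given a family $Y$ with $n$ feet, take a constant stable rational curve with $n+2h+1$ markings. Glue $n$ of them to the feet of $Y$, and $2h$ of them to each other in pairs, with $h$ chosen so that the total genus is $G$. Let $\alpha(Y)$ be the sequence of pull-backs of the $\alpha_G$. It does not depend on the chosen point of $\Mb_{0,n+2h+1}$. Rule (A) holds because $B$ can be regarded as a part of the constant curve. So $\alpha$ is a footed class, in the sense of the convention on sequences in Sec.\,\ref{sec2}.

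We check that $\alpha$ is numerically trivial. Choose the constant curve irreducible, and let $Y$ be a model of a $k$-attached configuration $\cC$. In the dual graph of a glued fibre, each component of $\cC$ is joined to the constant curve by $k+1$ paths without common edges. If all but at most $k$ edges are contracted, all these components therefore merge with the marked vertex. The other vertices come from the inserted trees, so the contracted graph is good. Thus the base of $Y$ maps into $U_G$. If it is projective of dimension $k$, then $\deg\alpha(Y)=0$.

By Proposition \ref{footed}, for large $G$ the class defined by $\alpha$ on $\Mb_{g,k+1}$ vanishes on $\M_{g,k+1}$, so it is supported on the boundary. Pull it back to $\M_{g,1}$ by attaching a constant smooth rational tail that carries all $k+1$ feet. The image of this map meets a single boundary divisor, so the pull-back is a multiple of $\psi_1$ and vanishes on $\M_g^1$. By (A), the pull-back is the value of $\alpha$ on the curve with one foot. This value is $(s^{G-g})^*\alpha_G$, as one sees by taking nodal curves of genus one in the definition of $s$. We conclude that
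\begin{equation}\label{final}
\beta_G\ \text{ stabilizes to }\ P_G(\kappa)\in A^k(\M_g^1)\quad\text{for all large }G.
\end{equation}

If the first assertion failed for infinitely many $G$, we could choose a sequence $\beta_G$ contradicting \eqref{final}. For the second assertion, recall that the $\kappa$-monomials of degree $k$ are linearly independent in the cohomology of $\M^1_{g_0}$ for large $g_0$ \cite{Har,MW}. This gives injectivity. If $(\beta_G)$ is a compatible sequence, then \eqref{final} for $g=g_0$ shows that $P_G$ is eventually equal to a fixed polynomial $P$. Then \eqref{final} gives $\beta_g=P(\kappa)$ for every $g$.
\end{proof}

\section{Conclusion}\label{sec6}

By Theorems \ref{rigid} and \ref{class}, a semisimple field theory carries no more information in the Chow ring than in its intersection numbers. In the homogeneous case, the Frobenius manifold that fixes the topological deformation of the principal hierarchy also fixes every cycle class of the theory.

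Theorem \ref{mumford} determines the inverse limit of the groups $A^k(\M_g^1)$. It does not show that these groups become constant for large $g$, and we have not obtained an explicit bound for $G_0$. The full analogue of Harer stability for Chow groups thus remains open.

The proofs of Theorems \ref{vanish} and \ref{rigid} are purely algebraic. Topology enters only afterwards, to identify the possible intersection numbers. An algebraic determination of these numbers, for instance on the spaces of polynomials of Lemma \ref{g0}, would lead to a proof of the classification that does not use mapping class groups.

\end{document}
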